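\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rem}[theo]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\IG}{\mathbb G}
\newcommand{\kc}{\mathcal C}
\newcommand{\ke}{\mathcal E}
\newcommand{\kf}{\mathcal F}
\newcommand{\kg}{\mathcal G}
\newcommand{\kl}{\mathcal L}
\newcommand{\km}{\mathcal M}
\newcommand{\ko}{\mathcal O}
\newcommand{\gothg}{\mathfrak g}
\newcommand{\gothn}{\mathfrak n}
\newcommand{\an}{\mathrm{an}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\delbar}{\bar\partial}
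\newcommand{\size}[1]{\lVert #1\rVert}
\newcommand{\defobj}[1]{\textbf{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\supp}{supp}

\title[GAGA for compact quotients]{A GAGA theorem for compact quotients of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a discrete subgroup of a complex linear algebraic group $G$ act freely, properly and cocompactly on a quasi-projective $G$-variety. The quotient is usually neither algebraic nor K\"ahler. We prove that its cohomology with values in any $G$-equivariant coherent sheaf can nevertheless be calculated algebraically if $G$ is reductive or unipotent, and more generally if the action is sharp. Serre's comparison theorem and the Dolbeault conjecture for nilmanifolds, recently settled by Hasegawa, Sillari and Tomassini, are two extreme cases. We deduce a formula for the Dolbeault cohomology of all compact quotients of complex reductive homogeneous spaces, and show that the formal deformations of every smooth sharp quotient are algebraic.
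\end{abstract}

\maketitle

\tableofcontents
\section*{Introduction}

On a projective variety, analytic and algebraic coherent cohomology agree \cite{Ser56}. No such statement makes sense on a general compact complex manifold. Many of the standard non-K\"ahler manifolds, however, are of the form $X=\Gamma\backslash Y$, where $Y$ is an algebraic variety and $\Gamma$ is a discrete subgroup of an algebraic group acting on $Y$. This is true for nilmanifolds with left-invariant complex structure, for linear Hopf manifolds, and for the quotients of $\SL_2(\IC)$ and their deformations. One would like to know whether the cohomology and the deformations of $X$ can be read off from these algebraic data.

The problem has received most attention for nilmanifolds. Rollenske \cite{Rol09} proved that their small deformations remain left-invariant as long as invariant forms compute the Dolbeault cohomology. Following \cite{CF01, CFGU00}, he asked if they always do. Hasegawa, Sillari and Tomassini \cite{HST26} have now given a positive answer. They use that the universal cover is $\IC^n$ with a polynomial action of the lattice \cite{HRSTW26}, and represent every Dolbeault class by a group cocycle with polynomial values. Formulas with a similar meaning were obtained by other methods for Hopf manifolds \cite{Ise60, Mal91} and for quotients of reductive groups by lattices \cite{Akh97}. See also \cite{OV26} for the algebraicity of sheaves on subvarieties of Hopf manifolds.

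We show that a general comparison theorem lies behind these cohomological results. An equivariant algebraic sheaf $\kf$ on $Y$ has equivariant Zariski cohomology groups $H^q_\Gamma(Y,\kf)$, which for affine $Y$ are just $H^q(\Gamma,\kf(Y))$. It also induces an analytic sheaf $\kf_X$ on $X$.

\begin{maintheo}[Theorems \ref{sharpness} and \ref{gaga}]
Let $G$ be a complex linear algebraic group acting on a quasi-projective scheme $Y$. Let $\Gamma\subset G$ act freely and properly discontinuously on $Y^\an$ with compact quotient $X$. Assume that $G$ is reductive, or that $G$ is unipotent, or that $\Gamma$ is cocompact in a real algebraic subgroup of $G$, or more generally that the action is sharp (Definition \ref{defsharp}). Then
\begin{equation}\label{comparison}
\iota: H^q_\Gamma(Y,\kf)\longrightarrow H^q(X,\kf_X)\tag{$\ast$}
\end{equation}
is an isomorphism for every $G$-equivariant coherent sheaf $\kf$ and all $q$.
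\end{maintheo}

Here $Y$ need not be smooth, affine or homogeneous, and $\Gamma$ need not be a lattice in a connected subgroup of $G$. Some hypothesis is necessary, since the conclusion can fail for $G=\IG_a\times \IG_m$ (Example \ref{failure}).

For reductive groups $H\subset G$ and any compact quotient $X=\Gamma\backslash G/H$ we obtain the formula
\[H^{p,q}(X)\cong\bigoplus_{W}H^q(\Gamma,W)\otimes \Hom_H\bigl(W,\Lambda^p(\gothg/\mathfrak h)^*\bigr),\]
where $W$ runs through the irreducible algebraic representations of $G$ (Section \ref{reductive}). For $H=1$ this is Akhiezer's formula \cite{Akh97}, which rests on the action of $G$ on $X$. In general there is no such action. In Section \ref{deformations} we show that every formal deformation of a smooth sharp quotient comes from an algebraic deformation of $Y$ with its $\Gamma$-action. We also extend the theorems of \cite{Rol09} and \cite{HST26} to all smooth quotients with $G$ unipotent.

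The idea of passing through forms of polynomial growth is taken from \cite{HST26}. There it yields the surjectivity of \eqref{comparison} for nilmanifolds, and the argument is completed with the finite-dimensional complex of invariant forms. We replace that complex by a vanishing theorem for the cohomology of $\Gamma$ with coefficients of polynomial growth (Theorem \ref{vanishing}). It is proved by viewing $Y$ both as a covering of $X$ and as an open subset of a projective variety. The growth estimate needed for reductive $G$ is, for homogeneous $Y$, a form of the sharpness theorem of Kassel and Tholozan \cite{KT24}. We prove it for all $Y$.

The theorem compares cohomology groups. It does not assert that every coherent sheaf on $X$ is algebraic, which is false already for a point on an elliptic curve $\Lambda\backslash\IC$. For groups of mixed type we leave the following open.

\begin{question}
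Is the action sharp whenever $\Gamma$ is Zariski dense in a connected group $G$ which has no non-trivial homomorphism to $\IG_a$?
\end{question}

\section{Cohomology with moderate growth}\label{machinery}

This section provides the three ingredients of the proof. After fixing the setting we compare growth on $\Gamma$ with growth on $Y$ in Section \ref{growth}. Section \ref{groupcohomology} contains the vanishing theorem for $\Gamma$. In Section \ref{dolbeault} we describe algebraic cohomology by differential forms.

\subsection{Algebraic uniformisations}

All schemes are quasi-projective over $\IC$. We write $Y$ also for the space of complex points when no confusion is possible. Group cohomology is that of abstract groups, with no condition on the cochains.

\begin{defin}
An \defobj{algebraic uniformisation} of a non-empty compact complex space $X$ is a triple $(Y,G,\Gamma)$. Here $G$ is a linear algebraic group acting on the scheme $Y$, and $\Gamma\subset G$ is a subgroup acting freely and properly discontinuously on $Y^\an$ with quotient $X$. We denote the covering map by $\pi:Y^\an\to X$.
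\end{defin}

The group $\Gamma$ is then discrete in $G$. We do not require $G$ to act faithfully. Thus a representation $V$ of $\Gamma$ can be included in the data by embedding $\Gamma$ into $G\times\GL(V)$.

\begin{exam}\label{examples}
\begin{enumerate}
\item A projective scheme uniformises itself, with $\Gamma=1$.
\item Let $N$ be a simply connected real nilpotent Lie group with a lattice $\Gamma$ and a left-invariant complex structure. Let $G$ be the unipotent group with Lie algebra $\gothn_\IC$ and put $Y=G/\exp(\gothn^{0,1})$. The orbit map $N\to Y$ is biholomorphic \cite{HRSTW26}, so $(Y,G,\Gamma)$ uniformises the nilmanifold $\Gamma\backslash N$.
\item For $Y=\IC^n\setminus 0$, $G=\GL_n(\IC)$ and $\Gamma$ generated by a contraction we get the linear Hopf manifolds.
\item For $Y=G/H$ we get the compact Clifford--Klein forms of $G/H$. These include the parallelisable manifolds $\Gamma\backslash G$ and the manifolds of Ghys (Example \ref{ghys}).
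\end{enumerate}
\end{exam}

For a $\Gamma$-equivariant sheaf $\kf$ on $Y$ in the Zariski topology, let $H^q_\Gamma(Y,\kf)$ be the derived functors of $\kf\mapsto\kf(Y)^\Gamma$, as in \cite[Chapter V]{Gro57}. If $\kf\to\kg^\bullet$ is an equivariant resolution by sheaves without higher cohomology on $Y$, these groups are the hypercohomology of $\Gamma$ with values in $\kg^\bullet(Y)$. In particular there is a spectral sequence
\begin{equation}\label{spectral}
H^p(\Gamma,H^q(Y,\kf))\Longrightarrow H^{p+q}_\Gamma(Y,\kf).
\end{equation}
The same construction applies to $Y^\an$. If $\kf$ is an equivariant $\ko_Y$-module, then $\kf^\an$ descends to a sheaf $\kf_X$ and $H^q_\Gamma(Y^\an,\kf^\an)=H^q(X,\kf_X)$. The map $\iota$ in \eqref{comparison} is pullback along $Y^\an\to Y$. Since analytification is exact, $\iota$ is also defined for bounded complexes and is compatible with long exact sequences.

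\begin{lem}\label{rational}
Let $\kf$ be a $G$-equivariant quasi-coherent sheaf. There is a complex $I^\bullet$ of rational $G$-modules with cohomology $H^*(Y,\kf)$ whose $\Gamma$-hypercohomology is $H^*_\Gamma(Y,\kf)$.
\end{lem}
\begin{proof}
Let $U$ be the disjoint union of the members of a finite affine open cover of $Y$. The action map $a:G\times U\to Y$ is equivariant, affine and faithfully flat, and its source is affine. So $\kf$ embeds into the $G$-equivariant quasi-coherent sheaf $a_*a^*\kf$, which has no higher cohomology. Iterate this with the cokernel and take global sections.
\end{proof}

\subsection{Moderate functions and sharp actions}\label{growth}

A \defobj{size} on a semialgebraic set $S$ is a continuous, proper, semialgebraic function $\size{\cdot}:S\to[1,\infty)$. A function $f$ on $S$ is \defobj{moderate} if $|f|\leq c\size{\cdot}^N$. Here and in the rest of this section $c$ and $N$ denote constants which may change from line to line.

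\begin{lem}\label{loja}
A semialgebraic function which is bounded on compact subsets of $S$ is moderate. In particular any two sizes define the same moderate functions.
\end{lem}
\begin{proof}
The function $r\mapsto\sup\{|f(y)|:\size y\leq r\}$ is finite and semialgebraic for large $r$. Hence it is bounded by a polynomial \cite[Proposition 2.6.1]{BCR98}.
\end{proof}

A quasi-projective scheme is a locally closed semialgebraic subset of $\IP^m(\IC)$, which we embed into the space of hermitian matrices. One plus the inverse distance to the boundary is a size on it. On a closed subgroup $G\subset\GL_m(\IC)$ we use the maximum $\size g$ of the operator norms of $g$ and $g^{-1}$. Then $\size{gh}\le\size g\size h$ and $\size{g^{-1}}=\size g$.

Every algebraic vector bundle $E$ is a subbundle of some $\ko(k)^r$, and so carries a continuous semialgebraic hermitian metric. By Lemma \ref{loja}, the notion of a moderate section does not depend on the choice of such a metric. If $E$ is $G$-equivariant and $g_y:E_y\to E_{gy}$ denotes the action, the same lemma on $G\times Y$ gives
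\begin{equation}\label{upper}
\size{gy}+|g_y|+|g_y^{-1}|\leq c\,\size g^N\size y^N.
\end{equation}
We need an inequality in the other direction.

\begin{defin}\label{defsharp}
An algebraic uniformisation is \defobj{sharp} if for every compact $C\subset Y$ there are $c$ and $N$ such that
\[\size\gamma\leq c\,\size{\gamma y}^N\qquad\text{for all }\gamma\in\Gamma,\ y\in C.\]
\end{defin}

This is modelled on the notion of Kassel and Kobayashi \cite{KK16} for homogeneous spaces of reductive groups. The condition is unchanged if $\Gamma$ is replaced by a subgroup of finite index. If $p:Y'\to Y$ is a proper $G$-morphism with $Y'\neq\emptyset$, then $(Y',G,\Gamma)$ is again an algebraic uniformisation of a compact space. It inherits sharpness because $\size{p(\cdot)}$ is a size on $Y'$.

\begin{theo}\label{sharpness}
An algebraic uniformisation $(Y,G,\Gamma)$ is sharp in each of the following cases:
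\begin{enumerate}
\item $\Gamma$ is cocompact in a real algebraic subgroup $L\subset G$.
\item $G$ is unipotent.
\item $G$ is reductive.
\end{enumerate}
\end{theo}
\begin{proof}
It suffices to consider $C=\{y:\size y\leq r\}$ with $r$ so large that $\Gamma C=Y$.

(i) Since $\Gamma$ acts properly and is cocompact in $L$, the group $L$ acts properly. So $(l,y)\mapsto\size{ly}$ is a size on $L\times C$. Apply Lemma \ref{loja} to the function $\size l$.

(ii) A discrete subgroup of a real unipotent group is cocompact in its real Zariski closure \cite[Chapter II]{Rag72}, so (i) applies.

(iii) We may assume that $G$ is connected. Choose Cartan and Iwasawa decompositions $G=KA^+K=KP$, where $P$ is generated by $A$ and the positive root groups. If $p$ ranges over a compact subset of $P$ and $t$ over $A^+$, then $t^{-1}pt$ stays bounded. Embed $G$ into $\GL_m(\IC)$ so that $K$ is unitary and $A$ consists of positive diagonal matrices, and put $B=\{g:\size g\leq 2\}$. Then $KBK=B$. Taking roots in $A^+$ shows that $g\in B^s$ for every integer $s\geq\max(1,\log_2\size g)$.

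We claim that there is a compact set $B'\subset G$ with
\begin{equation}\label{swap}
Bg\subset KgB'\qquad\text{for all }g\in G.
\end{equation}
Write $g=k_1tk_2$ with $t\in A^+$. For $b\in B$ write $bk_1=kp$ with $k\in K$ and $p\in P\cap B$. Then
\[bg=kptk_2=(kk_1^{-1})\,g\,\bigl(k_2^{-1}(t^{-1}pt)k_2\bigr),\]
and the last factor is bounded independently of $b$ and $g$. This proves \eqref{swap}.

Choose a finite set $S\subset\Gamma$ with $B'C\subset SC$. By \eqref{swap} we have $B\gamma C\subset K\gamma SC$ for all $\gamma\in\Gamma$. Since $BK=B$, induction gives
\begin{equation}\label{iterate}
B^s\gamma C\subset K\gamma S^sC.
\end{equation}

The function $z\mapsto\min\{\size g: gz\in C\}$ on $Y$ is semialgebraic. It is bounded on compact sets, since each of them is covered by finitely many translates of $C$. So it is moderate. Hence, given $\gamma\in\Gamma$ and $y\in C$, there is an $s\leq c(1+\log\size{\gamma y})$ such that $B^s\gamma y$ meets $C$. By \eqref{iterate} the set $\gamma S^s$ then meets the finite set $\{\delta\in\Gamma:\delta C\cap KC\neq\emptyset\}$. Therefore
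\[\size\gamma\leq c\,\bigl(\max_{\sigma\in S}\size\sigma\bigr)^s\leq c\,\size{\gamma y}^N.\qedhere\]
\end{proof}

\begin{rem}
For $Y=G/H$, part (iii) is a form of the main theorem of Kassel and Tholozan \cite{KT24}, who treat all closed subgroups $H$ of real reductive groups. As in their work, the proof really bounds the word length of $\gamma$.
\end{rem}

\subsection{A vanishing theorem for group cohomology}\label{groupcohomology}

We will use the following construction repeatedly. Let $Y$ be smooth and let $\varphi:Y\to Z$ be a differentiable map to a compact manifold such that $d\varphi$ is moderate. Let $(\ke^\bullet,d)$ be one of the de Rham or Dolbeault complexes of sheaves on $Y^\an$ considered below. For $V\subset Z$ open, let $\varphi_\md\ke^k(V)$ consist of those $\alpha\in\ke^k(\varphi^{-1}V)$ such that, for each compact $C\subset V$, we have a bound
\[|\alpha(y)|+|d\alpha(y)|\leq c\,\size y^N\qquad\text{on }\varphi^{-1}C.\]
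This defines a subcomplex of $\varphi_*\ke^\bullet$. Its terms are modules over the smooth functions on $Z$, so they have no higher cohomology. Their global sections are the forms on $Y$ with $\alpha$ and $d\alpha$ moderate, independently of $\varphi$.

One choice of $\varphi$ is a \defobj{good compactification} $j:Y\to\bar Y$, that is, $\bar Y$ is smooth and projective and $D=\bar Y\setminus Y$ is a simple normal crossing divisor. Take algebraic local coordinates with $D=\{z_1\cdots z_a=0\}$. By Lemma \ref{loja} the growth condition says that the coefficients of $\alpha$ and $d\alpha$ are locally $O(|z_1\cdots z_a|^{-N})$.

For a sharp uniformisation another choice is $\pi:Y\to X$. Indeed, $d\pi$ is moderate by \eqref{upper} and sharpness.

Let $B$ be a complex Banach space. Denote by $\Map_\md(\Gamma,B)$ the space of maps $u:\Gamma\to B$ with $|u(\gamma)|\leq c\size\gamma^N$ for some $c$ and $N$, and put
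\[Q(B)=\Map(\Gamma,B)/\Map_\md(\Gamma,B).\]
The group $\Gamma$ acts on these spaces by left translation and by right translation. The two module structures are isomorphic via $\gamma\mapsto\gamma^{-1}$.

\begin{theo}\label{vanishing}
Let $(Y,G,\Gamma)$ be a sharp uniformisation with $Y$ smooth and $G$ connected. Then $H^p(\Gamma,Q(B))=0$ for all $p\geq0$ and every Banach space $B$.
\end{theo}
\begin{proof}
Let $\ke^\bullet$ be the de Rham complex of smooth $B$-valued forms on $Y$. Let $\ke^\bullet_\md(Y)$ be the complex of global forms with $\alpha$ and $d\alpha$ moderate.

\emph{Step 1: the inclusion $\ke^\bullet_\md(Y)\subset\ke^\bullet(Y)$ is a quasi-isomorphism.}
Choose a good compactification. Since the sheaves involved are acyclic, it is enough to show that $j_\md\ke^\bullet(V)\subset j_*\ke^\bullet(V)$ is a quasi-isomorphism for every small coordinate polydisc $V=\{|z_i|<2\epsilon\}$ as above. Define a homotopy on $V\cap Y$ by
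\[h_t(z)_i=\begin{cases}\bigl((1-t)|z_i|+t\epsilon\bigr)\,z_i/|z_i|,& i\leq a,\\ (1-t)z_i,& i>a.\end{cases}\]
It is a deformation retraction onto a compact torus $T$. Points in a compact subset of $V$ stay in a compact subset of $V$. For $i\leq a$ we have $|h_t(z)_i|\geq|z_i|/2$, and the first derivatives of $h$ are $O(|z_1\cdots z_a|^{-1})$. So both $h_1^*$ and the usual homotopy operator $H$, which satisfies
\[h_1^*\alpha-\alpha=dH\alpha+Hd\alpha,\]
preserve bounds of the required type. The displayed identity gives such a bound for $dH\alpha$ as well. Hence restriction to $T$ is a homotopy equivalence from either complex to the $B$-valued de Rham complex of $T$.

\emph{Step 2: the local system on $X$ associated to $Q(B)$ has no cohomology.}
The complex $\pi_*\ke^\bullet$ is an acyclic resolution of the local system $\kl$ associated to $\Map(\Gamma,B)$. Let $\kl_\md\subset\kl$ correspond to $\Map_\md(\Gamma,B)$.

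Take a small ball $V\subset X$ with a lift $\tilde V\subset Y$. A form $\alpha$ on $\pi^{-1}V$ is the same as the family of forms $\gamma^*\alpha|_{\tilde V}$, $\gamma\in\Gamma$. By \eqref{upper} and sharpness, $\alpha$ lies in $\pi_\md\ke^k(V)$ if and only if these forms and their differentials are bounded by some $c\size\gamma^N$ on each compact subset of $\tilde V$. The radial homotopy operator of the ball, applied to each member of the family, preserves this condition. So $\pi_\md\ke^\bullet$ is an acyclic resolution of $\kl_\md$.

By Step 1 the map $H^*(X,\kl_\md)\to H^*(X,\kl)$ is therefore bijective, and $H^*(X,\kl/\kl_\md)=0$.

\emph{Step 3.} The homology of $Y$ is finite-dimensional, and $\Gamma$ acts trivially on it because $G$ is connected. So the Cartan--Leray spectral sequence of $\pi$ reads
\[E_2^{p,q}=H^p(\Gamma,Q(B))\otimes H^q(Y^\an,\IC)\Longrightarrow H^{p+q}(X,\kl/\kl_\md)=0.\]
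If $p$ were the least degree with $H^p(\Gamma,Q(B))\neq0$, the non-zero term $E_2^{p,0}$ would survive to $E_\infty$. This is a contradiction.
\end{proof}

Comparisons of ordinary with polynomially bounded group cohomology have been studied for combable groups, see \cite{Mey06}. In our situation the contraction with polynomial bounds comes from the algebraic structure of $Y$.

We also record a finiteness property of $\Gamma$. Recall that every reduced $G$-scheme has a projective $G$-equivariant resolution of singularities which is an isomorphism over the smooth locus \cite[3.9.1 and 3.36]{Kol07}.

\begin{lem}\label{colimits}
For any algebraic uniformisation, the functors $H^p(\Gamma,-)$ commute with filtered colimits of $\IC\Gamma$-modules.
\end{lem}
\begin{proof}
It suffices to show that the trivial module $\IC$ is of type $FP_\infty$ \cite[VIII.4]{Bro82}. Passing to a subgroup of finite index and to a resolution of $Y_{\mathrm{red}}$, we may assume that $G$ is connected and $Y$ is smooth. A triangulation of $X$ gives a complex $C_\bullet$ of finitely generated free $\IC\Gamma$-modules. Its homology modules are finite sums of copies of $\IC$, and $H_0\neq0$.

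Let $Z_i$ and $B_i$ be its cycles and boundaries. Suppose that $\IC$ and all $B_i$ are of type $FP_k$, which is true for $k=0$. Then all $Z_i$ are of type $FP_k$. Hence $B_i=C_{i+1}/Z_{i+1}$ and $H_0=C_0/B_0$ are of type $FP_{k+1}$, and so is the summand $\IC$ of $H_0$. The claim follows by induction.
\end{proof}

\subsection{The moderate Dolbeault complex}\label{dolbeault}

Dolbeault complexes with growth conditions are a classical tool, see for example \cite{HP86, KS96}. We need a version in the Zariski topology, on which $\Gamma$ acts. We use continuous forms in order to work with Banach spaces.

Let $E$ be an algebraic vector bundle on a smooth $Y$. Let $\kc^q$ be the sheaf on $Y^\an$ of continuous $E$-valued $(0,q)$-forms $\alpha$ such that the current $\delbar\alpha$ is also continuous.

\begin{lem}\label{local}
The complex $(\kc^\bullet,\delbar)$ is a fine resolution of $E^\an$.
\end{lem}
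\begin{proof}
In degree zero this is Weyl's lemma. Let $\alpha$ be a continuous $\delbar$-closed $(0,q)$-form near $0\in\IC^n$ with $q>0$, and let $\chi$ be a cut-off function equal to $1$ near $0$. Convolution $K$ with the Bochner--Martinelli--Koppelman kernel gives
\[\chi\alpha=\delbar K(\chi\alpha)+K(\delbar\chi\wedge\alpha).\]
The kernel is locally integrable, so $K(\chi\alpha)$ is continuous. The kernel is smooth away from the origin, so the last term is smooth near $0$. It is $\delbar$-closed there, hence locally $\delbar$ of a smooth form.
\end{proof}

For a Zariski open set $U\subset Y$ put
\[\km^q(U)=\{\alpha\in\kc^q(U):\alpha\text{ and }\delbar\alpha\text{ are moderate on }U\},\]
where growth is measured by a size on $U$. By Lemma \ref{loja} this is a complex of presheaves. It is $\Gamma$-equivariant if $E$ is.

\begin{prop}\label{resolution}
The complex $\km^\bullet$ is a resolution of $E$ by Zariski sheaves without higher cohomology.
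\end{prop}
\begin{proof}
Let $U=U_1\cup\dots\cup U_r$ be a Zariski open cover of an open set. Using Fubini--Study norms of homogeneous equations, we find smooth semialgebraic functions $\delta_i\geq0$ on $U$ with zero set $U\setminus U_i$. We normalise them so that $\sum\delta_i=1$. Let $\chi\geq0$ be a smooth function on $\IR$ which vanishes below $1/(2r)$ and equals $1$ from $1/r$ on. Then $\sum_k\chi(\delta_k)\geq1$, and
\[\rho_i=\chi(\delta_i)\big/\textstyle\sum_k\chi(\delta_k)\]
is a partition of unity with moderate differentials.

For any Zariski open $V\subset U$, the set $\{y\in V:\delta_i(y)\geq1/(2r)\}$ is closed both in $V$ and in $V\cap U_i$. So the sizes of $V$ and of $V\cap U_i$ both restrict to sizes on it. Hence multiplication by $\rho_i$, followed by extension by zero, maps $\km^q(V\cap U_i)$ to $\km^q(V)$. The standard homotopy now shows that the augmented \v Cech complex of $\km^q$ is exact for every finite cover. As $Y$ is noetherian, $\km^q$ is a sheaf. It is acyclic by Cartan's criterion \cite[II.5.9.2]{God58}.

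It remains to show that $\km^\bullet(U)$ is a resolution of $E(U)$ when $U$ is affine and $E|_U$ is trivial. We may take $E=\ko$. Let $j:U\to\bar U$ be a good compactification with boundary $D$. We claim that $j_\md\kc^\bullet$ resolves the sheaf $\ko^\an(*D)$ of meromorphic functions with poles along $D$.

Let $\alpha$ be a $\delbar$-closed local section and let $f$ be a local equation of $D$. For large $N$ the form $f^N\alpha$ is $O(|f|)$, so it extends continuously by zero. The extension is $\delbar$-closed. To see this, cut it off by a function of $|f|/\epsilon$ which vanishes near $D$. The resulting error in $\delbar$ is uniformly bounded and supported in sets whose measure tends to zero with $\epsilon$. In degree zero, $f^N\alpha$ is therefore holomorphic. In positive degree, Lemma \ref{local} gives locally $f^N\alpha=\delbar\beta$ with $\beta$ continuous, and then $\alpha=\delbar(f^{-N}\beta)$. This proves the claim.

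By compactness of $\bar U$ and Serre's theorem \cite{Ser56} we conclude
\[H^q(\km^\bullet(U))=\varinjlim_N H^q(\bar U^\an,\ko(ND)^\an)=\varinjlim_N H^q(\bar U,\ko(ND))=H^q(U,\ko).\]
This is $\ko(U)$ for $q=0$ and vanishes for $q>0$.
\end{proof}

\section{Compact quotients and their small deformations}\label{quotients}

We now prove the comparison theorem. We then make it explicit for reductive groups and apply it to the tangent sheaf.

\subsection{The comparison theorem}

\begin{theo}\label{gaga}
Let $(Y,G,\Gamma)$ be a sharp uniformisation of a compact complex space $X$. Then
\[\iota:H^q_\Gamma(Y,\kf)\to H^q(X,\kf_X)\]
is an isomorphism for every $G$-equivariant coherent sheaf $\kf$ on $Y$ and all $q$.
\end{theo}
\begin{proof}
Let $\Gamma^0$ be the intersection of $\Gamma$ with the identity component of $G$. Both sides are the invariants of the finite group $\Gamma/\Gamma^0$ in the corresponding spaces for $\Gamma^0$. So we may assume that $G$ is connected.

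\emph{Step 1: $Y$ is smooth and $\kf=E$ is locally free.}
By Lemma \ref{local} and Proposition \ref{resolution}, the map $\iota$ is induced on $\Gamma$-hypercohomology by the inclusion of bounded complexes $\km^\bullet(Y)\subset\kc^\bullet(Y)$. It is thus sufficient to prove
\begin{equation}\label{quotientacyclic}
H^p\bigl(\Gamma,\kc^q(Y)/\km^q(Y)\bigr)=0\qquad\text{for all }p,q.
\end{equation}

Let $\Gamma$ act on functions and forms by push-forward. Choose a relatively compact open set $O\subset Y^\an$ and a smooth function $\psi$ with compact support in $O$ such that $\sum_\gamma\gamma\psi=1$. Let $B$ be the space of all $\beta\in\kc^q(O)$ for which $\sup|\beta|+\sup|\delbar\beta|$ is finite. With this norm it is a Banach space. Define
\begin{align*}
R&:\kc^q(Y)\to\Map(\Gamma,B),& R(\alpha)(\gamma)&=(\gamma^{-1}\alpha)|_O,\\
S&:\Map(\Gamma,B)\to\kc^q(Y),& S(u)&=\sum_{\gamma\in\Gamma}\gamma\bigl(\psi\,u(\gamma)\bigr).
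\end{align*}
The sum is locally finite. Both maps are equivariant for left translation, and $S\circ R$ is the identity.

If $\alpha\in\km^q(Y)$, then $R(\alpha)\in\Map_\md(\Gamma,B)$ by \eqref{upper}. Conversely let $u\in\Map_\md(\Gamma,B)$ and $z\in Y$. Only those $\gamma$ with $\gamma^{-1}z\in\supp\psi$ contribute to $S(u)$ and $\delbar S(u)$ at $z$. Their number is bounded independently of $z$, and by sharpness each of them satisfies $\size\gamma\leq c\size z^N$. Together with \eqref{upper} this shows that $S(u)\in\km^q(Y)$.

So $\kc^q(Y)/\km^q(Y)$ is a direct summand of the $\Gamma$-module $Q(B)$, and \eqref{quotientacyclic} follows from Theorem \ref{vanishing}.

\emph{Step 2: $Y$ is smooth.}
On a smooth quasi-projective $G$-variety every $G$-equivariant coherent sheaf has a finite resolution by $G$-equivariant vector bundles \cite[Proposition 5.1.28]{CG97}. Apply Step 1 and the five lemma.

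\emph{Step 3: the general case.}
We argue by induction on $\dim Y$. Filtering $\kf$ by the powers of the nilradical, we may assume that $Y$ is reduced. Its singular locus $Z$ is $G$-stable and has smaller dimension. A $G$-equivariant coherent sheaf supported on $Z$ lives on an infinitesimal neighbourhood of $Z$, which inherits sharpness. So the theorem holds for such sheaves by induction.

Let $p:Y'\to Y$ be an equivariant resolution which is an isomorphism outside $Z$, and put $\kg=p^*\kf$. The triple $(Y',G,\Gamma)$ is sharp, so the theorem holds for $\kg$ by Step 2. Proper direct images of coherent sheaves commute with analytification \cite[XII.4.2]{SGA1}. Hence $\iota$ is an isomorphism for the complex $Rp_*\kg$.

The sheaves $R^ip_*\kg$ for $i>0$ are $G$-equivariant, coherent and supported on $Z$. The truncation triangles therefore show that $\iota$ is an isomorphism for $p_*\kg$. Finally the kernel and cokernel of $\kf\to p_*\kg$ are supported on $Z$, so it is an isomorphism for $\kf$.
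\end{proof}

\begin{cor}
For $G$-equivariant coherent sheaves $\kf$ and $\kg$ on a sharp uniformisation, analytification gives isomorphisms
\[\Ext^q_{Y,\Gamma}(\kf,\kg)\cong\Ext^q_X(\kf_X,\kg_X).\]
The left-hand side is taken in the category of $\Gamma$-equivariant $\ko_Y$-modules.
\end{cor}
\begin{proof}
The sheaves $\mathcal Ext^i(\kf,\kg)$ are coherent and $G$-equivariant, and they commute with analytification. Compare the two local-to-global spectral sequences.
\end{proof}

\begin{exam}\label{failure}
Let $G=\IG_a\times\IG_m$ act on $Y=\IC$ by translation through the first factor. Let $\Gamma=\{(\lambda,e^\lambda):\lambda\in\Lambda\}$ for a lattice $\Lambda\subset\IC$. Let $E$ be the trivial line bundle, with $\IG_m$ acting on the fibres by scalars. Then $e^z$ is an invariant holomorphic section. A non-zero polynomial with $f(z+\lambda)=e^\lambda f(z)$ would force $e^\lambda=1$ for all $\lambda\in\Lambda$, which is impossible. So $\iota$ is not surjective in degree zero.
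\end{exam}

\begin{rem}
Exponentials of this kind are the reason why the method of \cite{HST26} stops short of the solvmanifolds $\Gamma\backslash(\IC\ltimes\IC^2)$ studied in \cite{Kas13}. It can help to use an intermediate covering. On $Y=\IC^*\times\IC^2$ consider the group generated by
\[(\zeta,w_1,w_2)\mapsto(\tau\zeta,\lambda w_1,\lambda^{-1}w_2),\qquad|\tau|>1,\]
and by a lattice of translations of $\IC^2$ which this map normalises. The first coordinate of $\gamma y$ bounds the diagonal part of $\gamma$, and the other two then bound its translation part. So the action is sharp, and Theorem \ref{gaga} computes the Hodge numbers of the quotient from Laurent polynomials.
\end{rem}

\subsection{Quotients by subgroups of reductive groups}\label{reductive}

For reductive $G$ the comparison theorem holds unconditionally, and the algebraic side splits. Let $\hat G$ be the set of isomorphism classes of irreducible algebraic representations of $G$.

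\begin{theo}\label{formula}
Let $(Y,G,\Gamma)$ be an algebraic uniformisation of $X$ with $G$ reductive. Then for every $G$-equivariant coherent sheaf $\kf$
\[H^q(X,\kf_X)\cong\bigoplus_{W\in\hat G}\ \bigoplus_{i+j=q}H^i(\Gamma,W)\otimes\Hom_G\bigl(W,H^j(Y,\kf)\bigr).\]
\end{theo}
\begin{proof}
By Theorems \ref{sharpness} and \ref{gaga}, the left-hand side is the $\Gamma$-hypercohomology of the complex $I^\bullet$ of Lemma \ref{rational}. Rational $G$-modules are semisimple, so $I^\bullet$ is quasi-isomorphic to $\bigoplus_jH^j(Y,\kf)[-j]$. Decompose these modules into irreducibles and use Lemma \ref{colimits}.
\end{proof}

\begin{cor}\label{clifford}
Let $H\subset G$ be complex reductive groups and let $X=\Gamma\backslash G/H$ be a compact Clifford--Klein form. If $\mathcal V$ is the bundle on $X$ induced by a finite-dimensional algebraic representation $V$ of $H$, then
\[H^q(X,\mathcal V)\cong\bigoplus_{W\in\hat G}H^q(\Gamma,W)\otimes\Hom_H(W,V).\]
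In particular $H^*(\Gamma,W)=0$ for all but finitely many of the $W\in\hat G$ which contain a given irreducible representation of $H$.
\end{cor}
\begin{proof}
The variety $G/H$ is affine, so only $j=0$ contributes in Theorem \ref{formula}. The multiplicities are given by Frobenius reciprocity. The last assertion holds because $H^*(X,\mathcal V)$ is finite-dimensional.
\end{proof}

\begin{exam}\label{ghys}
Let $\Gamma\subset\SL_2(\IC)$ be a torsion-free cocompact lattice. Let $\rho:\Gamma\to\SL_2(\IC)$ be any representation such that the action $y\mapsto\gamma y\rho(\gamma)^{-1}$ on $Y=\SL_2(\IC)$ is proper and cocompact. The quotients $X_\rho$ were introduced by Ghys \cite{Ghy95}, who showed that for $\rho$ near the trivial representation they form the Kuranishi family of $\Gamma\backslash\SL_2(\IC)$.

Take $G=\SL_2(\IC)\times\SL_2(\IC)$ and let $S^k$ be the $k$-th symmetric power of $\IC^2$. We have $\ko(Y)=\bigoplus_kS^k\boxtimes S^k$. The left-invariant forms trivialise $\Omega^1_Y$, and the second factor acts on them through $S^2$. Hence
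\[H^{p,q}(X_\rho)\cong\bigoplus_{k\geq0}H^q\bigl(\Gamma,\,S^k\otimes\rho^*(S^k\otimes\Lambda^pS^2)\bigr).\]
So all Hodge numbers of all $X_\rho$ are finite sums of twisted Betti numbers of one hyperbolic $3$-manifold.
\end{exam}

\begin{exam}
Let $G=\Spin_8(\IC)$, with its real form $L=\Spin(7,1)$. Denote by $\omega_1$, $\omega_2$ the highest weights of the vector and adjoint representations of $L$, and by $\omega_3$, $\omega_4$ those of the half-spin representations. Let $Y\cong\SO_8(\IC)/\SO_7(\IC)$ be the complex unit sphere in $W(\omega_3)$. The group $L$ acts properly and transitively on $Y$ \cite{KY05}. So a torsion-free cocompact lattice $\Gamma\subset L$ defines a compact complex $7$-fold $X$. The branching rule for $\SO_7\subset\SO_8$ gives
\[\ko(Y)=\bigoplus_{k\geq0}W(k\omega_3),\qquad \Theta(Y)=\bigoplus_{k\geq1}W(k\omega_3)\oplus\bigoplus_{k\geq0}W(k\omega_3+\omega_2),\]
where $\Theta$ is the tangent sheaf.

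By \cite[VII.6.7]{BW00} we have $H^*(\Gamma,W)=0$ unless $W$ is isomorphic to its twist by the Cartan involution of $L$. This involution exchanges $\omega_3$ and $\omega_4$. Only $k=0$ remains, so
\[H^q(X,\ko_X)\cong H^q(\Gamma,\IC),\qquad H^q(X,\Theta_X)\cong H^q(\Gamma,\gothg).\]
Since $H^1(\Gamma,\gothg)=0$ by Weil's rigidity theorem \cite[Chapter VII]{Rag72}, the complex manifold $X$ is rigid.
\end{exam}

\subsection{Small deformations}\label{deformations}

From now on $Y$ is smooth. Let $A$ be a local Artin $\IC$-algebra. An \defobj{algebraic deformation} of $(Y,\Gamma)$ over $A$ is a flat $A$-scheme $Y_A$ with an action of $\Gamma$ by $A$-automorphisms, together with an equivariant identification of its closed fibre with $Y$. Here $Y_A$ need not be quasi-projective, and the action of $G$ need not extend.

\begin{theo}\label{formal}
Let $(Y,G,\Gamma)$ be a sharp uniformisation of a compact complex manifold $X$. For every $A$, the functor $Y_A\mapsto\Gamma\backslash Y_A^\an$ is an equivalence between the groupoid of algebraic deformations of $(Y,\Gamma)$ and the groupoid of deformations of $X$ over $A$.
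\end{theo}
\begin{proof}
We use induction on the length of $A$, the case $A=\IC$ being trivial. Let $A'\to A$ be a surjection with one-dimensional kernel, and assume the theorem for $A$. It suffices to show, for each algebraic deformation $Y_A$, that the functor induces an equivalence between the groupoids of liftings to $A'$.

Locally on $Y$, liftings of the smooth scheme $Y_A$ exist and any two are isomorphic. Their sheaf of automorphisms is $\Theta_Y$. They thus form a $\Gamma$-equivariant gerbe with band $\Theta_Y$. By \cite[IV.3]{Gir71} the existence of an equivariant lifting is equivalent to the vanishing of a class in $H^2_\Gamma(Y,\Theta_Y)$. If this class vanishes, the isomorphism classes of such liftings form a torsor under $H^1_\Gamma(Y,\Theta_Y)$, and their automorphism group is $H^0_\Gamma(Y,\Theta_Y)$.

The liftings of $\Gamma\backslash Y_A^\an$ are described in the same way by $H^i(X,\Theta_X)$ for $i=2,1,0$. Analytification of local liftings is a morphism of gerbes, so the two descriptions are related by $\iota$. This map is bijective by Theorem \ref{gaga}.
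\end{proof}

If $Y$ is affine, then $Y_A$ is a product. In that case every formal deformation of $X$ is obtained by deforming the action of $\Gamma$ through polynomial automorphisms.

\begin{rem}
One cannot expect the nearby fibres themselves to have an algebraic uniformisation, as a projective K3 surface with $\Gamma=1$ shows. Affineness is not preserved either. Nakamura \cite{Nak75} found a compact quotient of the affine group $\IC^*\ltimes\IC^2$ with small deformations whose universal cover is not Stein.
\end{rem}

For unipotent $G$ we can describe the Kuranishi family itself. Let $N\subset G$ be the real Zariski closure of $\Gamma$. It is a simply connected nilpotent Lie group which contains $\Gamma$ as a lattice and acts properly on $Y$. We call a form on $X$ \defobj{invariant} if its pullback to $Y$ is $N$-invariant, and similarly for complex structures.

\begin{theo}\label{unipotent}
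Let $(Y,G,\Gamma)$ be an algebraic uniformisation of a compact complex manifold $X$ with $G$ unipotent. Then:
\begin{enumerate}
\item For every $G$-equivariant vector bundle $E$, the inclusion of the invariant forms into the Dolbeault complex of $E_X$ is a quasi-isomorphism.
\item The Kuranishi family of $X$ consists of invariant complex structures.
\end{enumerate}
\end{theo}
\begin{proof}
Let $\Gamma'\supset\Gamma$ be another lattice in $N$ and put $X'=\Gamma'\backslash Y$. We first show that restriction $H^*(\Gamma',M)\to H^*(\Gamma,M)$ is bijective for every rational $G$-module $M$. For $M=\IC$ this is Nomizu's theorem \cite{Nom54}, since both sides are the cohomology of the Lie algebra of $N$. A finite-dimensional $M$ is an iterated extension of trivial modules, and the general case follows from Lemma \ref{colimits}. By Lemma \ref{rational}, the spectral sequence \eqref{spectral} and Theorems \ref{sharpness} and \ref{gaga}, the pullback
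\[H^*(X',E_{X'})\to H^*(X,E_X)\]
is therefore an isomorphism.

Choose $N$-invariant hermitian metrics on $Y$ and $E$. It follows that every harmonic form on $X$ is $\Gamma'$-invariant. Each rational point of $N$ generates a lattice together with $\Gamma$ \cite[Chapter II]{Rag72}, so the union of all the $\Gamma'$ is dense in $N$. Hence harmonic forms are invariant.

Green's operator $\mathsf G$ commutes with pullback along the finite coverings $X\to X'$. By the same density argument it preserves invariant forms. So the Hodge decomposition restricts to the invariant forms, which proves (i).

For (ii) we follow Rollenske \cite{Rol09}. Take $E=\Theta_Y$ and a basis $\eta_i$ of the harmonic $(0,1)$-forms. The Kuranishi family \cite{Kur62} is given by the convergent power series $\phi(t)$ determined recursively by
\[\phi(t)=\sum_it_i\eta_i+\tfrac12\,\delbar^*\mathsf G[\phi(t),\phi(t)].\]
The $\eta_i$ are invariant, and each operation on the right preserves invariance. So $\phi(t)$ is invariant, and so is the complex structure it defines.
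\end{proof}

If $N$ acts transitively, we are in the situation of Example \ref{examples}(ii). Theorem \ref{unipotent} then gives back the main theorem of \cite{HST26} and, with it, the unconditional form of the main theorem of \cite{Rol09}.

\end{document}
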